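\documentclass[11pt]{article}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\area}{{\rm area}}
\newcommand{\step}[1]{\medskip\noindent\underline{#1}\par\smallskip}

\begin{document}

\noindent{\Large\sc Antipodal distance and the area of a sphere}

\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\em Abstract.} Berger showed that a Riemannian two-sphere on which every point is far from its antipode has large area. The round sphere has been expected to give the best constant, and Pu's inequality confirms this when the antipodal map is an isometry. We prove the sharp inequality for every continuous self-map. It yields the sharp lower bound for the area of small geodesic spheres in three-manifolds. The proof also lowers the constant in the area bound for the shortest closed geodesic of a two-sphere from $4\sqrt2$ to $2\sqrt\pi$.

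\section{Introduction}

The displacement of a continuous map $f$ from a Riemannian two-sphere $(M,g)$ to itself is
$$
D(g,f)=\min_{x\in M}d(x,f(x)).
$$
On the unit sphere, which has area $4\pi$, the antipodal map has displacement $\pi$. If $f$ is an isometric involution without fixed points, then $D(g,f)$ is the systole of the projective plane $M/f$, and Pu's inequality \cite{Pu} reads $\area(g)\geq\frac4\pi D(g,f)^2$.

In order to estimate volumes of balls in dimension three, Berger \cite{Be} considered antipodal maps which are not isometries, and obtained the same inequality with a smaller constant. The question of whether $4/\pi$ is still the right constant goes back to this work; see \cite{Cr02,CK}. Pu's proof does not answer it, since that proof needs $f$ to preserve the conformal structure. For three-spheres there is no inequality of this kind with any constant \cite{Cr02}. To our knowledge the two-dimensional question has remained open, and we answer it here.

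\begin{theorem}\label{thm:main}
For every smooth Riemannian metric $g$ on the two-sphere $M$ and every continuous map $f\colon M\to M$,
$$
\area(g)\geq \frac4\pi\,D(g,f)^2 .
$$
Equality holds only when $g$ is round and $f$ is its antipodal map.
\end{theorem}

The first consequence concerns Berger's original problem. Below half the injectivity radius, geodesic spheres and balls are conjectured to be at least as large as the equator and the hemisphere of the round sphere in which they have the same radius (see \cite{CK}). Non-sharp bounds in all dimensions are due to Croke \cite{Cr80}. We obtain the conjecture for spheres in dimension three.

\begin{corollary}\label{cor:spheres}
In a complete Riemannian three-manifold of injectivity radius at least $2r$, every geodesic sphere of radius $r$ has area at least $\frac{16}{\pi}r^2$, and every ball of radius $r$ has volume at least $\frac{16}{3\pi}r^3$.
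\end{corollary}

The area bound is attained by the equator of the round three-sphere. The volume bound falls short of the conjectured $\frac8\pi r^3$.

The second consequence concerns closed geodesics. Croke \cite{Cr88} proved that a two-sphere has one of length at most $31\sqrt{\area}$. The constant was improved by Nabutovsky and Rotman \cite{NR} and by Sabourau \cite{Sa}, and the best value we know of is Rotman's $4\sqrt2\approx5.66$ \cite{Ro}. See \cite{MR} for recent related work.

\begin{corollary}\label{cor:geodesic}
Every Riemannian two-sphere has a nonconstant closed geodesic of length at most $2\sqrt{\pi\,\area(g)}$.
\end{corollary}

Here $2\sqrt\pi\approx3.54$. We do not reach the value $12^{1/4}\approx1.86$ conjectured by Calabi and Croke.

One step of the proof, a cut along a short arc, echoes the fail-safe step in Parlier's construction of short pants decompositions \cite{Pa}. There, a process is allowed to run until a length crosses a threshold. At that moment an area estimate provides a short arc, and surgery along the arc gives shorter curves. Our process is the Ricci flow, and the threshold is on the integral of the curvature along a closed geodesic. Beyond it there is again a short arc, which cuts the geodesic into two shorter loops.

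Two ideas are borrowed from other work. Obtaining a sharp inequality by following a quantity under the Ricci flow, with its rate of change controlled by a second variation, is the method of Bray, Brendle, Eichmair and Neves \cite{BBEN} and of Marques and Neves \cite{MN} in dimension three. The object we follow is a consistent choice of an inside for every short loop. It is a continuous analogue of the tangles of Robertson and Seymour \cite{RS}, whose relation to antipodal structures in planar graphs is due to Seymour and Thomas \cite{ST}.

\section{Preliminaries}

Throughout, $M$ is an oriented two-sphere, geodesics are parametrized by arclength, and $K$ is the Gauss curvature. We use the following theorem of Hamilton \cite{Ha} and Chow \cite{Ch}.

\begin{theorem}\label{thm:flow}
For any metric $g$ on $M$, the Ricci flow $\partial_tg_t=-2Kg_t$ with $g_0=g$ exists for $0\leq t<T=\area(g)/8\pi$. As $t\to T$, the metrics $g_t/\area(g_t)$ converge smoothly to a round metric. In particular $g_t\to0$ uniformly.
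\end{theorem}

For a geodesic $\gamma$ of length $m$ and a function $\phi$ on $[0,m]$, put
$$
I_\gamma(\phi)=\int_0^m\big(\phi'^2-K\phi^2\big)\,ds .
$$
Call $\gamma$ {\it stable} if $I_\gamma(\phi)\geq0$ whenever $\phi$ vanishes at both ends. An unstable geodesic can be shortened by an arbitrarily small variation with fixed ends. Write $I_{\sin}(\gamma)$ and $I_{\cos}(\gamma)$ for the values of $I_\gamma$ on $\sin(\pi s/m)$ and $\cos(\pi s/m)$. Then
\begin{equation}\label{eq:sum}
I_{\sin}(\gamma)+I_{\cos}(\gamma)=\frac{\pi^2}{m}-\int_\gamma K .
\end{equation}

A smooth function $\psi\geq0$ on $M$ is {\it $D$-negligible} if
$$
\int_\gamma\psi\leq\min\Big\{I_{\sin}(\gamma),\frac{\pi^2}{D}\Big\}
$$
for every stable geodesic $\gamma$ of length $D$. The zero function is $D$-negligible, and other choices are only needed for the case of equality.

The first lemma provides the short arcs.

\begin{lemma}[Shortcut lemma]\label{lem:shortcut}
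Let $\psi$ be $D$-negligible and let $c$ be a closed geodesic of length $2D$ with $\int_c(K+\psi)>2\pi^2/D$. Then some subarc of $c$ of length $D$ is unstable.
\end{lemma}

\begin{proof}
Let $\gamma_s$ be the subarc of length $D$ starting at $c(s)$. The mean values over $s$ of $\int_{\gamma_s}\psi$ and of $I_{\sin}(\gamma_s)$ are
$$
\frac12\int_c\psi\qquad\mbox{and}\qquad\frac{\pi^2}{2D}-\frac14\int_cK .
$$
If every $\gamma_s$ were stable, the first would be at most the second. This gives $\int_c(K+2\psi)\leq2\pi^2/D$, a contradiction.
\end{proof}

Consider now at most three distinct geodesics $\gamma_i$, all running from $p$ to $q$ and all of length $m$. They form a {\it taut system} if the following holds. Whenever curves $C^1$-close to the $\gamma_i$, with a common initial point and a common final point, all have length at most $m$, they all have length exactly $m$.

\begin{lemma}[Taut systems]\label{lem:taut}
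The geodesics of a taut system are stable, and there are weights $w_i\geq0$ with $\sum w_i=1$ such that:
\begin{itemize}
\item[(a)] for any real numbers $b_i$ there is $z\in T_pM$ with $b_i-\langle z,\dot\gamma_i(0)\rangle=\sum_jw_jb_j$ for all $i$;
\item[(b)] either $\sum w_i\int_{\gamma_i}K\leq0$ or $\sum w_iI_{\cos}(\gamma_i)\geq0$.
\end{itemize}
\end{lemma}

\begin{proof}
Stability follows by varying one geodesic at a time. Put $e_i=\dot\gamma_i(0)$ and $e_i'=\dot\gamma_i(m)$. Moving $p$ and $q$ with velocities $v$ and $v'$ changes the length of $\gamma_i$ at the rate $\langle v',e_i'\rangle-\langle v,e_i\rangle$. These rates cannot all be negative. By convex separation there are weights with
$$
\sum w_ie_i=0,\qquad\sum w_ie_i'=0 .
$$
The $e_i$ are at most three distinct points of a circle, so they are affinely independent. Hence $z$ can be chosen so that $b_i-\langle z,e_i\rangle$ does not depend on $i$. Taking the weighted mean identifies the common value and proves (a).

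We claim that $\langle e_i,e_j\rangle=\langle e_i',e_j'\rangle$ for all $i,j$. If three weights are positive, this follows from
$$
|w_ie_i+w_je_j|=w_l=|w_ie_i'+w_je_j'|,\qquad\{i,j,l\}=\{1,2,3\}.
$$
Otherwise exactly two are positive, say $w_1$ and $w_2$. Then $e_2=-e_1$ and $e_2'=-e_1'$, so $\gamma_1$ and $\gamma_2$ are the two halves of a closed geodesic. Sliding $p$ and $q$ along it with velocities $e_1$ and $e_1'$ keeps both halves of length $m$. If there is a third geodesic, its length changes at the rate $\langle e_1',e_3'\rangle-\langle e_1,e_3\rangle$. We can slide in either direction, so this rate vanishes by tautness. The claim follows.

There is therefore a linear isometry $J\colon T_pM\to T_qM$ with $Je_i=e_i'$ for all $i$. Let $\phi(s)=1$ if $J$ preserves orientation, and $\phi(s)=\cos(\pi s/m)$ if it does not. Let $N_i$ be the positive unit normal along $\gamma_i$, and put $n_i=N_i(0)$. For $v\in T_pM$, the fields
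$$
V_i=\langle v,e_i\rangle\,\dot\gamma_i+\langle v,n_i\rangle\,\phi\,N_i
$$
all equal $v$ at $p$ and $Jv$ at $q$. Let $Z_i$ be fields along $\gamma_i$ equal to a common vector $z$ at $p$ and to $0$ at $q$. By the first and second variation formulas, the curve $\exp(\varepsilon V_i+\varepsilon^2Z_i)$ has length
$$
m+\varepsilon^2\Big(\tfrac12\langle v,n_i\rangle^2I_{\gamma_i}(\phi)-\langle z,e_i\rangle\Big)+O(\varepsilon^3).
$$
Choose $z$ by (a), so that the coefficients of $\varepsilon^2$ agree. By tautness their common value is not negative, that is,
$$
\sum w_i\langle v,n_i\rangle^2I_{\gamma_i}(\phi)\geq0 .
$$
Summing over the two vectors $v$ of an orthonormal basis gives $\sum w_iI_{\gamma_i}(\phi)\geq0$, which is (b).
\end{proof}

We will work with the usual finite dimensional model for curves \cite[\S16]{Mi}. Given an integer $k$, a {\it path} is a sequence $\alpha=(x_0,\dots,x_k)$ in $M$, and a {\it loop} is a sequence $c=(x_i)$ indexed by $\Z/2k\Z$. Their energies are
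$$
E(\alpha)=k\sum d(x_i,x_{i+1})^2,\qquad E(c)=2k\sum d(x_i,x_{i+1})^2 .
$$
A path is {\it $D$-short} if $E<D^2$, and a loop is {\it $D$-short} if $E<4D^2$. Two paths with the same ends form a loop $\alpha\bar\beta$ based at their initial point, of energy $2E(\alpha)+2E(\beta)$. The {\it sample} of a curve of length $\ell$ is the path or loop whose vertices cut it into arcs of equal length. Its energy is at most $\ell^2$.

Consecutive vertices of a $D$-short loop or path are at distance less than $D\sqrt{2/k}$. We fix a reference metric $\bar g$, and always take $k$ so large that consecutive vertices are close compared with the injectivity radii of $\bar g$ and of all the metrics under consideration. Then $E$ is smooth near the closure of the set of $D$-short loops, and depends smoothly on the metric. Its critical points are the samples of closed geodesics. For paths with fixed ends, they are the samples of geodesics.

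Let $\omega$ be the area form of $\bar g$, normalized to have integral $1$. Join consecutive vertices of a loop $c$ by short $\bar g$-geodesics. The integral of $\omega$ over a $2$-chain bounded by this polygon is a well defined element $a(c)\in\R/\Z$, and it depends continuously on $c$.

A {\it triple} consists of three paths with the same ends. It can be thought of as the spine of a pair of pants. If $F$ is a lift of $a$ to $\R/2\Z$, the {\it defect} of a triple $(\alpha,\beta,\zeta)$ is
$$
F(\alpha\bar\beta)+F(\beta\bar\zeta)+F(\zeta\bar\alpha)\in\Z/2\Z .
$$
Where $F$ is continuous, the defect is locally constant. A {\it $D$-filling} of $g$ is a continuous lift $F$ of $a$ to $\R/2\Z$, defined on the $D$-short loops, such that every triple of $D$-short paths has defect zero. A $D$-filling restricts to a $D'$-filling for $D'<D$. Applying the definition to three constant paths shows that $F$ vanishes on constant loops.

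\begin{lemma}[Fillings]\label{lem:fill}
\begin{itemize}
\item[(1)] If $D=D(g,f)>0$ and $\bar g=g$, then $g$ has a $D$-filling.
\item[(2)] If $g$ has a $D$-filling for the value $k$, it has one for the value $2k$.
\item[(3)] Fix $k$. If $g_j\to g$, $D_j\to D$ and each $g_j$ has a $D_j$-filling, then $g$ has a $D$-filling.
\end{itemize}
\end{lemma}

\begin{proof}
(1) The polygon of a $D$-short loop $c$ has length less than $2D$. Its points are thus at distance less than $D$ from $x_0$, and it misses $f(x_0)$. Let $F(c)$ be the integral of $\omega$ over a $2$-chain in the plane $M\setminus\{f(x_0)\}$ bounded by the polygon. This is well defined and continuous in $c$. The three loops of a triple have the same vertex $x_0$, and they add up to zero as $1$-chains, so the defect vanishes.

(2) Deleting the vertices of odd index does not increase the energy. Given a $D$-short loop with $4k$ vertices, take the value of $F$ on the loop of even vertices and add the signed $\omega$-areas of the small triangles $x_{2i}x_{2i+1}x_{2i+2}$. In the defect of a triple these areas cancel in pairs.

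(3) Cover the $D$-short loops of $g$ by countably many small balls, each of which is $D_j$-short for $g_j$ when $j$ is large. On each ball $a$ has only two continuous lifts. By a diagonal argument, a subsequence of the fillings is eventually constant on each ball. Its limit is a $D$-filling of $g$.
\end{proof}

\section{Proof of main theorem}

By Lemma \ref{lem:fill}(1), it is enough to prove the following statement. Indeed, a sphere of constant curvature $\pi^2/D^2$ has diameter $D$, and its only self-map of displacement $D$ is the antipodal map.

\begin{proposition}\label{prop:fill}
If $g$ has a $D$-filling, then $\area(g)\geq\frac4\pi D^2$. If equality holds, then $K\equiv\pi^2/D^2$.
\end{proposition}

We will carry a filling along the Ricci flow while letting its scale decrease slowly. The next lemma does this for a short time.

\begin{lemma}\label{lem:step}
Let $(g_h)_{h\geq0}$ be a smooth family of metrics with $\partial_hg_h=-2u_hg_h$. Suppose that $g_0$ has a $D$-filling $F$ and that $u_0=K+\psi$, where $K$ is the curvature of $g_0$ and $\psi$ is $D$-negligible for $g_0$. Let $\kappa>\pi^2/D$. Then $g_h$ has a $(D-\kappa h)$-filling for all small $h$, with the same value of $k$.
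\end{lemma}

The proof of the lemma occupies the next three steps. We write $E_h$ for the energy in $g_h$. Note that the $g_h$-length of a fixed curve $\gamma$ has derivative $-\int_\gamma u_h$.

\step{Main step}

Put
$$
G(h,c)=E_h(c)-4(D-\kappa h)^2,\qquad\mathcal S_h=\{c:G(h,c)<0\}.
$$
Loops of $\mathcal S_0$ keep their value of $F$. New short loops can only appear near the set
$$
\mathcal X=\{c:G(0,c)=0,\ \partial_hG(0,c)\leq0\}.
$$
More precisely, any open set $\mathcal U$ containing $\mathcal S_0\cup\mathcal X$ contains $\mathcal S_h$ for all small $h$.

Otherwise there are $h_j\to0$ and loops $c_j\in\mathcal S_{h_j}\setminus\mathcal U$, which we may assume converge to a loop $c\notin\mathcal U$. We have $G(h_j,c_j)<0\leq G(0,c_j)$. Thus $G(0,c)=0$, and $\partial_hG(0,c)\leq0$ by the mean value theorem. So $c\in\mathcal X$, a contradiction.

\step{Fail-safe step}

We now extend $F$ across $\mathcal X$. In this step all lengths are measured in $g_0$. Let $c\in\mathcal X$. We claim that $c$ lies in the closure of $\mathcal S_0$, and that $F(c')$ has a limit as $c'\in\mathcal S_0$ tends to $c$.

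Suppose first that $c$ is not a critical point of $E_0$. Then $\mathcal S_0$ meets a suitable small neighborhood of $c$ in a half-ball. On this connected set $F$ agrees with one local lift of $a$, and the claim holds.

Otherwise $c$ is the sample of a closed geodesic of length $2D$, which we also denote by $c$. We have
$$
0\geq\partial_hG(0,c)=-4D\int_cu_0+8D\kappa ,
$$
so $\int_c(K+\psi)\geq2\kappa>2\pi^2/D$. By Lemma \ref{lem:shortcut}, some subarc $c|_{[s,s+D]}$ is unstable. Shortening it slightly and sampling the resulting closed curve shows that $c$ is in the closure of $\mathcal S_0$. It also shows that there is a $D$-short path $\zeta$ from $c(s)$ to $c(s+D)$. This is the short arc along which we cut.

Let $c'\in\mathcal S_0$ be close to $c$. Joining its vertices by geodesics gives a closed curve of length $\ell'<2D$. Parametrize it periodically by arclength, with the vertices at $\sigma_0=0,\sigma_1,\dots,\sigma_{2k-1}$. For $v\in[0,1]$, let $c'_v$ be the loop whose vertices have parameters
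$$
(1-v)\sigma_i+v\Big(s+\frac{i\,\ell'}{2k}\Big).
$$
By convexity, $E_0(c_v')\leq(1-v)E_0(c')+v\ell'^2$, so $c'_v\in\mathcal S_0$. As $c'\to c$, the loops $c'_v$ converge, uniformly in $v$, to the loops with vertices $c(vs+iD/k)$. The difference $F(c_1')-F(c')$ is the variation of a continuous lift of $a$ along $c_v'$, so it has a limit.

Write $c_1'=\alpha'\bar\beta'$. The paths $\alpha'$ and $\beta'$ have energy at most $\ell'^2/4$, so they are $D$-short. They converge to the samples $\alpha$ and $\beta$ of the two halves of $c$ between $c(s)$ and $c(s+D)$. Moving the two ends of $\zeta$ to those of $\alpha'$ gives a $D$-short path $\zeta'$. As $F$ is a filling,
$$
F(c_1')=-F(\beta'\bar\zeta')-F(\zeta'\bar\alpha').
$$
The limit loops $\beta\bar\zeta$ and $\zeta\bar\alpha$ have energy $2D^2+2E_0(\zeta)<4D^2$, so $F$ is continuous at both. Hence $F(c_1')$ has a limit, and the claim is proved.

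Thus $F$ extends to a continuous lift of $a$ on $\mathcal S_0\cup\mathcal X$. For each $c$ in this set, choose a small $r_c$ such that $a$ has a continuous lift on the ball $B(c,3r_c)$ which agrees with $F$ wherever both are defined. If $B(c,r_c)$ meets $B(c',r_{c'})$ and $r_{c'}\leq r_c$, then $B(c',r_{c'})\subset B(c,3r_c)$. The two lifts agree at $c'$, and therefore on the connected set $B(c',r_{c'})$. So $F$ extends continuously to the open set $\mathcal U=\bigcup B(c,r_c)$. By the main step, it is now defined on $\mathcal S_h$ for all small $h$.

\step{Defects of triples}

It remains to show that, for small $h$, triples of $(D-\kappa h)$-short paths of $g_h$ have defect zero. Suppose this fails for arbitrarily small values $h_1$. For such a value, choose $0<\varepsilon<h_1$ so that some triple of nonzero defect has $E_{h_1}\leq(D-\kappa h_1-\varepsilon)^2$ on each of its paths.

By compactness there is a least $h\in[0,h_1]$ for which some triple of nonzero defect has $E_h\leq m^2$ on each of its paths, where
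$$
m=D-\kappa h-\varepsilon .
$$
Since $F$ is a filling of $g_0$, we have $h>0$. Among these triples, choose one with the fewest paths of energy exactly $m^2$, and call those paths {\it active}. There is at least one, since $h$ is least.

Small changes of the triple preserve its defect. Each active path is therefore a local minimum of $E_h$ with fixed ends, so it is the sample of a $g_h$-geodesic of length $m$. The distinct geodesics $\gamma_i$ obtained in this way form a taut system. Indeed, suppose there were nearby curves with common ends and lengths at most $m$, one of them shorter than $m$. We could replace the active paths by the samples of these curves and move the ends of the other paths accordingly. This would reduce the number of active paths.

Let $w_i$ be the weights of Lemma \ref{lem:taut}, and put $b_i=\int_{\gamma_i}u_h$. Take $z$ as in part (a) of that lemma. Vary the $\gamma_i$ so that their initial point moves with velocity $z$ and their final point stays fixed. For small $\tau>0$, the curves at parameter $\tau$ all have $g_{h-\tau}$-length
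$$
m+\tau\sum w_ib_i+O(\tau^2).
$$
If $\sum w_ib_i<\kappa$, this is less than $m+\kappa\tau=D-\kappa(h-\tau)-\varepsilon$. Sampling these curves would then contradict the minimality of $h$. Hence
$$
\sum w_i\int_{\gamma_i}u_h\geq\kappa .
$$

Now let $h_1\to0$ and pass to a subsequence. In the limit we obtain stable $g_0$-geodesics $\gamma_i$ of length $D$, and weights $w_i$, for which
\begin{equation}\label{eq:fast}
\sum w_i\int_{\gamma_i}(K+\psi)\geq\kappa>\frac{\pi^2}{D}
\end{equation}
and one of the alternatives of Lemma \ref{lem:taut}(b) holds. In the first alternative, the left side of (\ref{eq:fast}) is at most $\sum w_i\int_{\gamma_i}\psi\leq\pi^2/D$. In the second, it is at most
$$
\sum w_i\Big(\int_{\gamma_i}K+I_{\sin}(\gamma_i)+I_{\cos}(\gamma_i)\Big)=\frac{\pi^2}{D}
$$
by (\ref{eq:sum}). Both contradict (\ref{eq:fast}), and Lemma \ref{lem:step} is proved.

\step{Running the flow}

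Let $g$ have a $D$-filling, and let $g_t$, $0\leq t<T$, be its Ricci flow. Suppose that
$$
D^2>\frac\pi4\,\area(g)=2\pi^2T .
$$
Choose $\lambda>2\pi^2$ with $D^2>\lambda T$, and put $D(t)=\sqrt{D^2-\lambda t}$. Then $D(t)\geq D(T)>0$ and $-D'(t)>\pi^2/D(t)$.

Identify $M$ with the standard sphere and consider its parallels, parametrized by longitude. By Theorem \ref{thm:flow}, there is $T_1<T$ such that their speed in $g_{T_1}$, as maps from $\R/\Z$, is everywhere less than $2D(T)$. Placing $2k$ vertices on each parallel at equally spaced longitudes gives a continuous family of $D(T_1)$-short loops of $g_{T_1}$, which begins and ends with a constant loop. Using Lemma \ref{lem:fill}(2), take $k$ large enough for all the metrics $g_t$ with $t\leq T_1$, and large enough that a continuous real lift of $a$ changes by $\pm1$ along this family. A filling vanishes on constant loops, so $g_{T_1}$ has no $D(T_1)$-filling.

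Consider the set of $t\in[0,T_1]$ for which $g_t$ has a $D(t)$-filling. It contains $0$, and it is closed by Lemma \ref{lem:fill}(3). Let $t$ be its largest element, so that $t<T_1$. Apply Lemma \ref{lem:step} at time $t$, with $\psi=0$ and
$$
\frac{\pi^2}{D(t)}<\kappa<-D'(t).
$$
Since $D(t+h)\leq D(t)-\kappa h$ for small $h>0$, the set also contains $t+h$. This contradiction proves the inequality in Proposition \ref{prop:fill}.

\step{The case of equality}

Suppose that $\area(g)=\frac4\pi D^2$, and that $K\neq\pi^2/D^2$ at every point of some closed ball $B$. If a stable geodesic $\gamma$ of length $D$ has $I_{\sin}(\gamma)=0$, then $\sin(\pi s/D)$ solves the Jacobi equation, so $K=\pi^2/D^2$ all along $\gamma$. Hence $I_{\sin}$ is positive on the compact set of stable geodesics of length $D$ which meet $B$. It follows that every sufficiently small $\psi\geq0$ supported in $B$ is $D$-negligible. Fix such a $\psi\not\equiv0$.

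Apply Lemma \ref{lem:step} to $g_h=e^{-2h(K+\psi)}g$, and then apply the inequality just proved to $g_h$. For every $\kappa>\pi^2/D$ and all small $h$, we find
$$
\area(g)-\Big(8\pi+2\int_M\psi\Big)h+O(h^2)=\area(g_h)\geq\frac4\pi(D-\kappa h)^2 .
$$
Comparing the terms of first order gives $8\pi+2\int_M\psi\leq8D\kappa/\pi$. Letting $\kappa\to\pi^2/D$ gives $\int_M\psi\leq0$, a contradiction. So $K\equiv\pi^2/D^2$. This completes the proofs of Proposition \ref{prop:fill} and Theorem \ref{thm:main}.

\section{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor:spheres}]
The geodesic sphere of radius $r$ about $x$ is a smoothly embedded two-sphere. Let $f$ send $\exp_x(rv)$ to $\exp_x(-rv)$ for each unit vector $v$. The geodesic of length $2r$ through $x$ joining these two points is minimizing. So $f$ has displacement at least $2r$ in the induced metric, and Theorem \ref{thm:main} gives the area bound. Integrating over the radius gives the volume bound.
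\end{proof}

The second proof uses figure-eight curves in the manner of \cite{CC,NR,Sa}.

\begin{proof}[Proof of Corollary \ref{cor:geodesic}]
Let $L$ be the length of a shortest nonconstant closed geodesic, and take $\bar g=g$. Birkhoff's curve shortening process (see \cite{Cr88}) gives two facts about piecewise smooth closed curves of length less than $L$. Each of them can be contracted to a point through such curves. A continuous family of them which begins and ends with constant curves sweeps out $M$ with degree zero. So the integral of $\omega$ over a contraction of $c$ through such curves is a well defined real number $F(c)$, with the sign chosen so that it lifts $a$. It varies continuously in families, and it changes sign when $c$ is reversed.

We claim that
\begin{equation}\label{eq:eight}
F(c_1c_2)=F(c_1)+F(c_2)
\end{equation}
whenever $c_1$ and $c_2$ have the same base point and total length less than $L$. The difference of the two sides is an integer, and it is constant along continuous families of such pairs. Any pair can be deformed, without increasing its length, to a pair of geodesic polygons with a fixed number of short sides. So if (\ref{eq:eight}) fails, then by compactness it fails for a pair of least total length.

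Neither curve of this pair is constant. By minimality both are geodesic loops, and their four outgoing unit vectors at the base point add up to zero. Four unit vectors in a plane with zero sum form two opposite pairs. Hence one of $c_1$, $c_1c_2$ and $c_1\bar c_2$ is a closed geodesic shorter than $L$. This is impossible, which proves (\ref{eq:eight}).

Now let $\alpha,\beta,\zeta$ have the same ends and lengths less than $L/4$. Applying (\ref{eq:eight}) and then retracting $\bar\beta\beta$, we get
$$
F(\alpha\bar\beta)+F(\beta\bar\zeta)=F(\alpha\bar\beta\beta\bar\zeta)=F(\alpha\bar\zeta)=-F(\zeta\bar\alpha).
$$
So $F$, restricted to polygons and reduced modulo $2$, is an $(L/4)$-filling. Proposition \ref{prop:fill} gives $\area(g)\geq L^2/4\pi$.
\end{proof}

\end{document}
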